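\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\DD}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\dA}{\,\mathrm{d}A}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\symdiff}{\mathbin{\triangle}}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\arsinh}{arsinh}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmout}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title{Poincar\'e series on arbitrary Riemann surfaces}
\author{Claude}
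\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Poincar\'e series operator $\Theta$, which pushes integrable quadratic differentials forward under a covering $Y\to X$ of hyperbolic Riemann surfaces. When $X$ has finite area, McMullen's solution of Kra's theta conjecture shows that $\|\Theta\|=1$ exactly when the covering is amenable. For surfaces of infinite type this criterion fails. We determine, for all $X$ and $Y$, when $\|\Theta\|=1$: this happens exactly when the covering is \emph{locally amenable}, a condition on the monodromy along loops of bounded length. We also estimate $1-\|\Theta\|$ from both sides, with constants that do not depend on the topology of either surface.

Our main tool is an inequality of Cheeger type with absolute constants. It compares the least cost of writing a given differential as a Poincar\'e series with a weighted isoperimetric constant of the covering. As a further consequence, we characterise the extremal quasiconformal maps that remain extremal when lifted to a given covering surface.
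\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a hyperbolic Riemann surface, and let $Q(X)$ be the Banach space of holomorphic quadratic differentials $\psi$ on $X$ with $\|\psi\|=\int_X|\psi|<\infty$. This space is trivial only for the thrice-punctured sphere, which we exclude throughout. A connected unbranched covering $\pi\colon Y\to X$ gives rise to the \emph{Poincar\'e series operator}
\[ \Theta=\Theta_\pi\colon Q(Y)\to Q(X), \]
which sums a differential over the sheets of the covering. It is surjective, and $\|\Theta\|\leq 1$ by the triangle inequality. It is also the coderivative of the map $\pi^*\colon\Teich(X)\to\Teich(Y)$ between Teichm\"uller spaces that is given by lifting complex structures. So the question
\begin{equation}\label{eqn:question}
 \text{\emph{for which coverings is $\|\Theta\|<1$?}}
\end{equation}
asks both whether a definite amount of cancellation must occur in every Poincar\'e series, and whether lifting contracts the Teichm\"uller metric by a definite factor.

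This question goes back to Kra, whose \emph{theta conjecture} asserted that $\|\Theta\|<1$ for the universal covering of a surface of finite area. (We refer to \cite{Kra72} for background.) Ohtake \cite{Oht82} showed that $\|\Theta\|=1$ for regular coverings whose deck group is finitely generated and abelian. Recall that the loops based at a point $x\in X$ act on the fibre $\pi^{-1}(x)$ by path lifting. The covering is \emph{amenable} if, for every $\eps>0$ and every finite collection of such loops, there is a finite non-empty set $E\subset\pi^{-1}(x)$ with $|E\gamma\symdiff E|\leq\eps|E|$ for each loop $\gamma$ in the collection. McMullen proved Kra's conjecture in the following strong form.

\begin{thmout}[\cite{McM89}]\label{thmout:mcm}
Suppose that $X$ has finite area. If $\pi$ is amenable, then $\|\Theta\|=1$ and $\pi^*$ is an isometry. Otherwise $\|\Theta\|<1$, and $\pi^*$ is contracting.
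\end{thmout}

This theorem underlies McMullen's approach to Thurston's skinning map \cite{McM90}. Barrett and Diller \cite{BD96} later obtained explicit estimates by a different method, which applies when $Y$ has finitely generated fundamental group.

McMullen also treats individual differentials on an arbitrary surface $X$: if the covering is non-amenable, then each non-zero $\psi\in Q(X)$ requires some cancellation. When $Q(X)$ is infinite-dimensional, however, this does not bound the norm, and indeed Theorem~\ref{thmout:mcm} is false for general $X$. There are non-amenable universal coverings with $\|\Theta\|=1$ (compare Ohtake's study \cite{Oht92} of this case), and there are further examples even when $X$ has bounded geometry; see Section~\ref{sec:ex}. In this paper we answer \eqref{eqn:question} for all coverings. The answer is expressed in terms of the following notion, in which the base point is allowed to move.

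Every cusp of $X$ has a neighbourhood bounded by a horocycle of length $1$. Let $X_0$ be the complement of these open neighbourhoods.

\begin{defi}\label{def:local}
For $R\geq 1$, the \emph{expansion of $\pi$ at scale $R$} is
\[ \kappa(R)=\kappa_\pi(R)=\inf_{x\in X_0}\ \inf_{E}\ \max_{\gamma}\ \frac{|E\gamma\symdiff E|}{|E|}. \]
Here $E$ ranges over the finite non-empty subsets of $\pi^{-1}(x)$, and $\gamma$ over the loops at $x$ of hyperbolic length at most $R$. We say that $\pi$ is \emph{locally amenable} if $\kappa(R)=0$ for all $R$.
\end{defi}

A quasiconformal map is \emph{extremal} if it has the least maximal dilatation in its homotopy class relative to the ideal boundary.

\begin{thm}\label{thm:main}
For any covering $\pi\colon Y\to X$, the following are equivalent.
\begin{enumerate}[(a)]
 \item $\|\Theta\|=1$.\label{item:norm}
 \item The covering is locally amenable.\label{item:local}
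 \item Some extremal quasiconformal map of $X$ that is not conformal lifts to an extremal map of $Y$.\label{item:lift}
 \item The map $\pi^*$ preserves the Teichm\"uller distance between some pair of distinct points.\label{item:pair}
\end{enumerate}
If these conditions fail, then $\pi^*$ is Lipschitz with constant less than $1$ on every bounded subset of $\Teich(X)$.
\end{thm}

If $X$ has finite area, then $X_0$ is compact and local amenability is the same as amenability. So we recover the criterion in Theorem~\ref{thmout:mcm}. The equivalence of \ref{item:norm} and \ref{item:local} has a quantitative form, in which the topology of the two surfaces plays no role.

\begin{thm}\label{thm:gap}
For every $R\geq 2$ there is $c(R)>0$ such that every covering satisfies
\begin{equation}\label{eqn:gaplower}
 1-\|\Theta\|\geq c(R)\,\kappa(R)^2.
\end{equation}
If all closed geodesics of $X$ have length at least $\ell>0$, then also
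\begin{equation}\label{eqn:gapupper}
 1-\|\Theta\|\leq C\kappa(R)+C(\ell)\,e^{-R/2},
\end{equation}
where $C$ is an absolute constant and $C(\ell)$ depends only on $\ell$. If there is no such $\ell$, then $\pi$ is locally amenable and $\|\Theta\|=1$.
\end{thm}

\subsection*{A Cheeger inequality for Poincar\'e series}
Both theorems will be deduced from a statement about a single differential.

\begin{defi}\label{def:weights}
A \emph{weight} for $\pi$ is a locally Lipschitz function $w\colon Y\to[0,1]$ whose sum over every fibre is $1$. For $\psi\in Q(X)\setminus\{0\}$, the \emph{excess} and the \emph{isoperimetric constant} of $\psi$ are
\[ \exc(\psi)=\inf_{\Theta\phi=\psi}\frac{\|\phi\|}{\|\psi\|}-1
 \qquad\text{and}\qquad
 h(\psi)=\inf_{w}\frac{1}{\|\psi\|}\int_Y|\nabla w|\,|\pi^*\psi|. \]
The second infimum is over all weights, and the gradient is measured in the hyperbolic metric.
\end{defi}

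Thus $h(\psi)$ is small when the mass of $\psi$ can be shared among the sheets of the covering in proportions that vary slowly.

\begin{thm}\label{thm:cheeger}
There is an absolute constant $c>0$ such that, for every covering $\pi\colon Y\to X$ and every $\psi\in Q(X)\setminus\{0\}$,
\[ c\,h(\psi)^2\leq\exc(\psi)\leq 2h(\psi). \]
\end{thm}

We emphasise that the constants involve neither the injectivity radius of $X$ nor the zeros of $\psi$.

\subsection*{Lifts of extremal maps}
Theorem~\ref{thm:cheeger} also tells us \emph{which} extremal maps have extremal lifts. A \emph{Hamilton sequence} for a Beltrami coefficient $\mu$ on $X$ is a sequence $\psi_n\in Q(X)$ with $\|\psi_n\|=1$ and $|\int_X\mu\psi_n|\to\|\mu\|_\infty$. A quasiconformal map is extremal if and only if its Beltrami coefficient has such a sequence (Theorem~\ref{thm:HKRS}).

\begin{thm}\label{thm:lifts}
Let $f$ be a quasiconformal map of $X$ with Beltrami coefficient $\mu\neq0$. The lift of $f$ to $Y$ is extremal if and only if $\mu$ has a Hamilton sequence $(\psi_n)$ with $h(\psi_n)\to0$.
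\end{thm}

\subsection*{Ideas of the proofs}
The basic mechanism is due to McMullen \cite{McM89}. If $\Theta\phi=\psi$ with little cancellation, then the meromorphic function $\phi/\pi^*\psi$ has nearly constant argument. Its modulus should therefore vary slowly, and this produces almost invariant sets.

On a general surface, the mass of $\psi$ may be spread over an arbitrarily large region and $\psi$ may vanish to arbitrarily high order, so there is no compactness with which to make this argument uniform. Instead, we apply gradient estimates on discs whose radii are adapted to the zeros of $\psi$. The number of nearby zeros is at most logarithmic in a doubling ratio of $|\psi|$, and such logarithms can be absorbed by a local maximal function whose integral is at most $C\|\psi\|$. (The principle that most of the mass of a holomorphic function lies where it has bounded doubling is familiar from Luecking's work \cite{Lue81} on Bergman spaces.) All estimates take place in the universal covering, which is why the injectivity radius does not enter.

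In the opposite direction, we apply the Bergman projection to $w\cdot\pi^*\psi$ and estimate the error by the Cauchy--Pompeiu formula. To obtain Theorem~\ref{thm:main}, we also need differentials concentrated near a prescribed point. These come from a geometric limit of the groups of deck transformations; geometric limits were already used in this context in \cite{McM89}.

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} contains background material and a local estimate for quadratic differentials. We prove Theorem~\ref{thm:cheeger} in Section~\ref{sec:cheeger}, and relate $h$ to $\kappa$ in Section~\ref{sec:local}. Theorems~\ref{thm:main}, \ref{thm:gap} and~\ref{thm:lifts} follow in Section~\ref{sec:proofs}. In Section~\ref{sec:ex}, we apply the criterion to three classes of coverings.

\subsection*{Basic notation}
The unit disc $\DD$ carries the hyperbolic metric $\rho(z)|\mathrm{d}z|$, where $\rho(z)=2/(1-|z|^2)$. Distance $d$, area $\mathrm{d}A$ and gradients refer to this metric. The open hyperbolic disc of radius $t$ about $z$ is $B(z,t)$, and its area is $V_t$. The corresponding metric ball in $X$ is $B_X(x,t)$. The letters $C$ and $c$ denote positive constants that may change from line to line. They are absolute unless a dependence is indicated.

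\section{Preliminaries}\label{sec:prelim}

\subsection*{Passing to the universal covering}
Write $X=\Gamma\backslash\DD$ and $Y=H\backslash\DD$, where $H\leq\Gamma$ are torsion-free Fuchsian groups. We identify functions and differentials on $X$ and $Y$ with their lifts to $\DD$. Let $\Omega=H\backslash\Gamma$. The fibre of $\pi$ over the image of $z\in\DD$ is $\{\omega z\colon\omega\in\Omega\}$. Loops of length at most $R$ at this point correspond to the elements $\gamma\in\Gamma$ with $d(z,\gamma z)\leq R$, and these act on $\Omega$ by right multiplication. In this notation,
\[ \Theta\phi=\sum_{\omega\in\Omega}\omega^*\phi. \]

The \emph{density} of a quadratic differential $\psi$ is the function $b=|\psi|/\rho^2$, so that $\|\psi\|=\int_Xb\dA$. With a weight $w$ we associate the probability vectors $p(z)\in\ell^1(\Omega)$ and the $\Gamma$-invariant function $G$ given by
\begin{equation}\label{eqn:pG}
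 p_\omega(z)=w(\omega z)\qquad\text{and}\qquad G=\sum_{\omega\in\Omega}|\nabla p_\omega|.
\end{equation}
Then $p_\omega(\gamma z)=p_{\omega\gamma}(z)$ for $\gamma\in\Gamma$, and $\int_Y|\nabla w|\,|\pi^*\psi|=\int_XbG\dA$.

We use the following unfolding identity repeatedly. If $g\geq0$ is $\Gamma$-invariant and $k\geq0$ is a function of the distance, then
\begin{equation}\label{eqn:unfold}
 \int_X\int_\DD k(d(z,\zeta))\,g(\zeta)\dA(\zeta)\dA(z)=\int_\DD k(d(0,\zeta))\dA(\zeta)\cdot\int_Xg\dA.
\end{equation}
The same identity holds on $Y$.

\subsection*{Projections and extremal maps}
We require two classical results.

\begin{thm}[The Bergman projection {\cite[Chapter III]{Kra72}}]\label{thm:projection}
Let $\eta$ be a measurable quadratic differential on a hyperbolic surface $Z$, with $\int_Z|\eta|<\infty$. Then the integral
\[ P\eta(z)=\frac3\pi\int_\DD\frac{(1-|\zeta|^2)^2}{(1-z\bar\zeta)^4}\,\eta(\zeta)\dd x\dd y\qquad(\zeta=x+iy) \]
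converges absolutely and defines an element of $Q(Z)$ with $\|P\eta\|\leq3\|\eta\|$. The operator $P$ commutes with pull-back by automorphisms of $\DD$, and is the identity on $Q(Z)$.
\end{thm}

Let $\psi\in Q(X)$, and let $u\geq0$ be a measurable function on $Y$ with sum $1$ over every fibre. By dominated convergence,
\begin{equation}\label{eqn:rightinverse}
 \Theta P(u\psi)=\sum_{\omega\in\Omega}P\bigl((u\circ\omega)\psi\bigr)=P\psi=\psi.
\end{equation}
Hence $\Theta$ is surjective and $0\leq\exc(\psi)\leq2$. Setting $e_0=\inf_{\psi\neq0}\exc(\psi)$, we have $\|\Theta\|=1/(1+e_0)$, and so
\begin{equation}\label{eqn:gapexcess}
 e_0/3\leq1-\|\Theta\|\leq e_0.
\end{equation}

\begin{thm}[Hamilton, Krushkal, Reich and Strebel; see \cite{Str78,GL00}]\label{thm:HKRS}
A quasiconformal map of a hyperbolic Riemann surface is extremal if and only if its Beltrami coefficient has a Hamilton sequence.
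\end{thm}

\subsection*{Local estimates for quadratic differentials}
Let $\psi\neq0$ be a holomorphic quadratic differential on $\DD$, with density $b$. Moving $z$ to the origin and applying Cauchy's estimates, we obtain
\begin{equation}\label{eqn:cauchy}
 b(z)+|\nabla b(z)|\leq C\int_{B(z,1/2)}b\dA
\end{equation}
away from the zeros of $\psi$. Define $M_t(z)=\sup_{B(z,t)}b$. If $\psi\in Q(X)$, then \eqref{eqn:cauchy} and \eqref{eqn:unfold} give
\begin{equation}\label{eqn:maximal}
 \int_XM_t\dA\leq CV_{t+1}\|\psi\|.
\end{equation}
The next lemma is a version of a standard estimate for logarithmic derivatives.

\begin{lemma}[Zeros and doubling]\label{lem:zeros}
Let $t\geq3$ and $o\in\DD$. Let $z_1,\dots,z_k$ be the zeros of $\psi$ in $B(o,t+2)$, listed with multiplicity, and set
\[ N=1+\log\frac{M_{t+3}(o)}{M_t(o)},\qquad m(z)=N+\sum_{j=1}^k\frac1{d(z,z_j)}. \]
Then $k\leq C(t)N$, and $|\nabla\log b|\leq C(t)\,m$ on $B(o,t+1)$. Furthermore,
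\begin{equation}\label{eqn:absorb}
 \int_{B(o,t+1)}m\dA\leq C(t)N\qquad\text{and}\qquad N^2M_t(o)\leq CM_{t+3}(o).
\end{equation}
\end{lemma}
\begin{proof}
In this proof, constants may depend on $t$. We can assume that $o=0$. On $U=B(0,t+3)$ the Euclidean and hyperbolic metrics are comparable, and $\nabla\log\rho$ is bounded. Let $L=\sup_U|\psi|$. There is $\xi\in\overline{B(0,t)}$ with $|\psi(\xi)|\geq ce^{-N}L$.

Write $\psi=\mathcal BF$, where $\mathcal B$ is the Blaschke product of the disc $U$ with zeros $z_1,\dots,z_k$. Then $|F|\leq L$ on $U$. At $\xi$, each factor of $\mathcal B$ has modulus at most some $\theta=\theta(t)<1$. Therefore
\[ L\geq|F(\xi)|\geq c\,\theta^{-k}e^{-N}L, \]
and $k\leq CN$. The function $\log(L/|F|)$ is non-negative and harmonic on $B(0,t+2)$, and is at most $CN$ at $\xi$. By Harnack's inequality, its gradient is at most $CN$ on $B(0,t+1)$. On this disc we also have $|\mathcal B'/\mathcal B|\leq C\sum_j1/d(z,z_j)$. This proves the gradient bound.

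The first inequality in \eqref{eqn:absorb} follows from $k\leq CN$. The second holds because $(1+\log s)^2\leq 2s$ for $s\geq1$.
\end{proof}

\subsection*{Cusps and short geodesics}
Recall the collar lemma (see \cite[Chapter 4]{Bus92}). A sufficiently short primitive closed geodesic is simple, and has an embedded collar whose width tends to infinity as its length tends to zero. The cusp neighbourhoods bounded by horocycles of length $2$ are embedded and pairwise disjoint.

A point $z\in\DD$ lies over $X_0$ if and only if every parabolic element of $\Gamma$ moves it by at least $2\arsinh(1/2)$. Hence, if all closed geodesics of $X$ have length at least $\ell$, then
\begin{equation}\label{eqn:thick}
 d(z,\gamma z)\geq\ell':=\min\{\ell,2\arsinh(1/2)\}\qquad\text{for $z$ over $X_0$ and $\gamma\in\Gamma\setminus\{1\}$.}
\end{equation}

\begin{lemma}[Mass in the cusps]\label{lem:cusps}
Every $\psi\in Q(X)$ satisfies $\int_{X_0}|\psi|\geq\|\psi\|/2$.
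\end{lemma}
\begin{proof}
Represent a component of $X\setminus X_0$ as $\{x+iy\colon y>1\}$ modulo $z\mapsto z+1$. Since $\psi$ is integrable, it has the form $\psi=q\,g(q)\,\mathrm{d}z^2$, where $q=e^{2\pi iz}$ and $g$ is holomorphic on $\DD$. The circular means of $|g|$ increase with the radius, so $e^{2\pi y}\int_0^1|\psi(x+iy)|\dd x$ is non-increasing in $y$. Consequently the mass of $\{y>1\}$ is at most that of $\{1/2<y\leq1\}$. The latter regions lie in $X_0$, and are disjoint for different cusps.
\end{proof}

\begin{lemma}[Short geodesics]\label{lem:short}
For every $R\geq1$ there is $\ell(R)>0$ with the following property. If $x$ lies on a closed geodesic of length less than $\ell(R)$, then $x\in X_0$ and the inner infimum in Definition~\ref{def:local} vanishes at $x$. In particular, $\kappa(R)=0$.
\end{lemma}
\begin{proof}
Choose $\ell(R)$ so that the collar has width greater than $R$. Then all loops at $x$ of length at most $R$ lie in the cyclic group generated by the primitive geodesic. None of them is parabolic, so $x\in X_0$. Consider an orbit of this cyclic group in the fibre. If it is finite, we take it as the set $E$. Otherwise we take long intervals in it.
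\end{proof}

\section{Weights and cancellation: The proof of Theorem~\ref{thm:cheeger}}\label{sec:cheeger}

Throughout this section, we fix $\psi\in Q(X)$ with $\|\psi\|=1$, and denote its density by $b$. We begin with the upper bound.

\begin{prop}[From weights to differentials]\label{prop:upper}
Let $w$ be a weight, and set $\phi=P(w\psi)$. Then $\Theta\phi=\psi$ and
\[ \|\phi\|\leq1+2\int_Yb\,|\nabla w|\dA. \]
\end{prop}
\begin{proof}
The first claim is \eqref{eqn:rightinverse}. Put $\eta=w\psi$, so that $\int_Y|\eta|=1$. Since $(1-|\zeta|^2)^2\eta$ is integrable over $\DD$, there are radii $r_n\to1$ such that the integral of $(1-|\zeta|^2)^3|\eta|$ over the circle $|\zeta|=r_n$ tends to zero. Apply the Cauchy--Pompeiu formula to $(1-|\zeta|^2)^3\eta$ on the discs $|\zeta|<r_n$. As
\[ -\frac1{\pi\zeta}\,\bar\partial\bigl((1-|\zeta|^2)^3\eta\bigr)=\frac3\pi(1-|\zeta|^2)^2\eta-\frac{(1-|\zeta|^2)^3}{\pi\zeta}\,\bar\partial\eta, \]
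we obtain
\[ |\eta(0)-\phi(0)|\leq\frac1\pi\int_\DD\frac{(1-|\zeta|^2)^3}{|\zeta|}\,|\bar\partial\eta|\dd x\dd y. \]
Now $|\bar\partial\eta|=|\psi|\,|\bar\partial w|=\rho^3b\,|\nabla w|/2$ and $\rho(0)^2=4$. So
\[ \frac{|\eta(0)-\phi(0)|}{\rho(0)^2}\leq\int_\DD k(d(0,\zeta))\,(b\,|\nabla w|)(\zeta)\dA(\zeta),\qquad k(d(0,\zeta))=\frac{(1-|\zeta|^2)^2}{4\pi|\zeta|}. \]
By M\"obius invariance, the same inequality holds with $0$ replaced by any point of $\DD$. The total mass of the kernel is $\frac1\pi\int_\DD|\zeta|^{-1}\dd x\dd y=2$. Applying \eqref{eqn:unfold} on $Y$ gives $\int_Y|\eta-\phi|\leq2\int_Yb\,|\nabla w|\dA$, which proves the claim.
\end{proof}

For the lower bound, we distribute the mass over each fibre in proportion to $|\phi|$.

\begin{prop}[From differentials to weights]\label{prop:lower}
Let $\phi\in Q(Y)$ satisfy $\Theta\phi=\psi$. Then there is a weight $w$ such that, for all $\delta\in(0,1]$,
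\[ \int_XbG\dA\leq C\left(\frac{\|\phi\|-1}{\delta}+\delta\right). \]
\end{prop}
\begin{proof}
Let $\phi_\omega=\omega^*\phi$, let $a_\omega$ be its density, and set
\[ a=\sum_{\omega\in\Omega}a_\omega,\qquad u=a-b,\qquad p_\omega=\frac{a_\omega}{a}. \]
The functions $a$ and $u$ are $\Gamma$-invariant, $u\geq0$, and $\int_Xu\dA=\|\phi\|-1$.

By \eqref{eqn:cauchy}, the map $\Phi=(\phi_\omega)\colon\DD\to\ell^1(\Omega)$ is locally bounded, and hence holomorphic. Near any point $z_0$ we can write $\Phi=(z-z_0)^j\tilde\Phi$ with $\tilde\Phi(z_0)\neq0$, and then $p_\omega=|\tilde\Phi_\omega|/\|\tilde\Phi\|_1$. So the $p_\omega$ extend to locally Lipschitz functions on $\DD$ with sum $1$. They arise from a weight $w$ as in \eqref{eqn:pG}.

The meromorphic functions $f_\omega=\phi_\omega/\psi$ satisfy $\sum f_\omega=1$ and $\sum|f_\omega|=a/b\geq1$. Differentiating the two expressions $p_\omega=a_\omega/a=|f_\omega|/\sum_{\omega'}|f_{\omega'}|$, we find that, almost everywhere,
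\begin{equation}\label{eqn:twobounds}
 bG\leq2\sum_\omega|\nabla a_\omega|\qquad\text{and}\qquad G\leq2\sum_\omega|\nabla\im f_\omega|.
\end{equation}
The second inequality uses the Cauchy--Riemann equations.

Set $v=b\sum_\omega|\im f_\omega|$. The triangle inequality for the plane vectors $(\re f_\omega,|\im f_\omega|)$ shows that $b^2+v^2\leq a^2$. Thus
\begin{equation}\label{eqn:v}
 v\leq u+\sqrt{2bu}.
\end{equation}

Now fix $o\in\DD$, and let $z_j$, $k$, $N$ and $m$ be as in Lemma~\ref{lem:zeros}, with $t=3$. We claim that
\begin{equation}\label{eqn:localclaim}
 \int_{B(o,1)}bG\dA\leq\frac C\delta\int_{B(o,2)}u\dA+C\delta M_6(o).
\end{equation}
To prove this, divide $B(o,1)$ into the set $Z_1$ where $m>1/\delta$ and the set $Z_2$ where $m\leq1/\delta$.

By \eqref{eqn:absorb}, the area of $Z_1$ is at most $\min\{C\delta N,V_1\}$. By \eqref{eqn:cauchy} and the first part of \eqref{eqn:twobounds}, we have
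\[ bG\leq C\int_{B(o,2)}a\dA\leq CM_3(o)+C\int_{B(o,2)}u\dA \]
almost everywhere on $B(o,1)$. Hence
\begin{equation}\label{eqn:Z1}
 \int_{Z_1}bG\dA\leq C\delta NM_3(o)+C\int_{B(o,2)}u\dA.
\end{equation}

For $z\in Z_2$, let $D_z=B\bigl(z,1/(2m(z))\bigr)\subset B(o,2)$. The radius of $D_z$ is at most $d(z,z_j)/2$ for every $j$. So $D_z$ contains no zero of $\psi$, and
\[ \tfrac23m(z)\leq m(\zeta)\leq2m(z)\qquad\text{for $\zeta\in D_z$.} \]
By Lemma~\ref{lem:zeros}, it follows that $b(z)\leq Cb(\zeta)$ for $\zeta\in D_z$. Each $\im f_\omega$ is harmonic on $D_z$. The interior gradient estimate and the second part of \eqref{eqn:twobounds} therefore yield
\[ b(z)G(z)\leq Cm(z)^3\int_{D_z}v\dA. \]
Given $\zeta$, the points $z\in Z_2$ with $\zeta\in D_z$ lie in $B(\zeta,1/m(\zeta))$, which has area at most $C/m(\zeta)^2$. Moreover, such points exist only if $m(\zeta)\leq2/\delta$. Using Fubini's theorem, then \eqref{eqn:v} and the inequality $m\sqrt{2bu}\leq u/\delta+\delta bm^2$, we conclude that
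\begin{equation}\label{eqn:Z2}
 \int_{Z_2}bG\dA\leq C\int_{B(o,2)\cap\{m\leq2/\delta\}}mv\dA\leq\frac C\delta\int_{B(o,2)}u\dA+C\delta\int_{B(o,2)}bm^2\dA.
\end{equation}

It remains to bound the last integral. For $z\in B(o,2)$ and every $j$, we have $b(z)\leq CM_3(o)\,d(z,z_j)$. Indeed, this is trivial if $d(z,z_j)\geq1/2$, and otherwise follows from \eqref{eqn:cauchy} because $b(z_j)=0$. So, by the Cauchy--Schwarz inequality,
\[ bm^2\leq2N^2b+2k\sum_j\frac{b}{d(z,z_j)^2}\leq CM_3(o)\Bigl(N^2+k\sum_j\frac1{d(z,z_j)}\Bigr)\leq CNM_3(o)\,m \]
on $B(o,2)$. By \eqref{eqn:absorb}, the integral of $bm^2$ over this disc is at most $CN^2M_3(o)\leq CM_6(o)$. Together with \eqref{eqn:Z1} and \eqref{eqn:Z2}, this proves \eqref{eqn:localclaim}.

Both sides of \eqref{eqn:localclaim} are $\Gamma$-invariant functions of $o$. Integrating over $X$ and using \eqref{eqn:unfold} and \eqref{eqn:maximal}, we obtain the proposition.
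\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cheeger}]
Proposition~\ref{prop:upper} gives $\exc(\psi)\leq2h(\psi)$. Proposition~\ref{prop:lower} gives $h(\psi)\leq C(\exc(\psi)/\delta+\delta)$ for all $\delta\in(0,1]$. Since $\exc(\psi)\leq2$, we may take $\delta=\sqrt{\exc(\psi)/2}$, or let $\delta\to0$ if the excess vanishes.
\end{proof}

\section{Local amenability and isoperimetric constants}\label{sec:local}

We now compare $h$ with the expansion $\kappa$. First we show that expansion at a single scale bounds $h$ from below, however the mass of the differential is distributed.

\begin{prop}[Expansion forces variation]\label{prop:expansion}
For every $R\geq1$ there is $c(R)>0$ such that $h(\psi)\geq c(R)\kappa(R)$ for every covering and every $\psi\in Q(X)\setminus\{0\}$.
\end{prop}
\begin{proof}
We may suppose that $\|\psi\|=1$ and $\kappa=\kappa(R)>0$. By Lemma~\ref{lem:short}, all closed geodesics have length at least $\ell(R)$. By \eqref{eqn:thick} and a comparison of areas, there is $n=n(R)$ such that the set
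\[ S(z)=\{\gamma\in\Gamma\colon d(z,\gamma z)\leq R\} \]
has at most $n$ elements whenever $z$ lies over $X_0$. Put $\alpha=\kappa/n$ and $T=R+1$.

Let $w$ be a weight, with $p$ and $G$ as in \eqref{eqn:pG}. Define a $\Gamma$-invariant pseudometric $\Delta$ on $\DD$, and a $\Gamma$-invariant function $J$, by
\[ \Delta(z,\zeta)=\min\{\alpha,\|p(z)-p(\zeta)\|_1\},\qquad J(z)=\int_{B(z,T)}\Delta(z,\zeta)\dA(\zeta). \]
We estimate $\int_XbJ\dA$ from both sides.

Let $z$ lie over $X_0$. Following Namioka \cite{Nam64}, consider the finite sets $E_s=\{\omega\colon p_\omega(z)>s\}$ for $s>0$. By the definition of $\kappa$,
\[ \sum_{\gamma\in S(z)}\|p(\gamma z)-p(z)\|_1=\int_0^1\sum_{\gamma\in S(z)}|E_s\gamma\symdiff E_s|\dd s\geq\kappa\int_0^1|E_s|\dd s=\kappa. \]
So $\Delta(z,\gamma z)=\alpha$ for some $\gamma\in S(z)$. The disc $B(z,1)$ is contained in both $B(z,T)$ and $B(\gamma z,T)$. Integrating the triangle inequality over this disc gives $\alpha V_1\leq J(z)+J(\gamma z)=2J(z)$. By Lemma~\ref{lem:cusps},
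\begin{equation}\label{eqn:Jlower}
 \int_XbJ\dA\geq\frac{\alpha V_1}{4}.
\end{equation}

For the upper bound, let $\Lambda>0$, and let $\sigma$ be a geodesic segment of length $T$ starting at a point $z\in\DD$. Almost every such segment avoids the zeros of $\psi$ and satisfies $\|p(z)-p(\zeta)\|_1\leq\int_\sigma G$ for all $\zeta\in\sigma$. If $\int_\sigma|\nabla\log b|\leq\Lambda$, then $b(z)\leq e^\Lambda b$ on $\sigma$. Otherwise, we use the bounds $\Delta\leq\alpha$ and $b(z)\leq M_T$ on $\sigma$. In either case,
\[ b(z)\Delta(z,\zeta)\leq e^\Lambda\int_\sigma bG+\frac\alpha\Lambda\int_\sigma M_T\,|\nabla\log b|\qquad\text{for all $\zeta\in\sigma$.} \]
Integrate over $\zeta\in B(z,T)$ in polar coordinates, and then over $z\in X$. Since the geodesic flow preserves Liouville measure, we get
\begin{equation}\label{eqn:Jupper}
 \int_XbJ\dA\leq TV_T\left(e^\Lambda\int_XbG\dA+\frac\alpha\Lambda\int_XM_T\,|\nabla\log b|\dA\right).
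\end{equation}
By Lemma~\ref{lem:zeros} with $t=T+1$, every $o\in\DD$ satisfies
\[ \int_{B(o,1)}M_T\,|\nabla\log b|\dA\leq C(R)NM_t(o)\leq C(R)M_{t+3}(o). \]
Hence the last integral in \eqref{eqn:Jupper} is at most $C(R)$, by \eqref{eqn:unfold} and \eqref{eqn:maximal}. We can thus choose $\Lambda=\Lambda(R)$ so that the second term contributes at most $\alpha V_1/8$ to \eqref{eqn:Jupper}. Comparing with \eqref{eqn:Jlower}, we see that $\int_XbG\dA\geq c(R)\kappa$.
\end{proof}

Conversely, an almost invariant subset of one fibre gives a weight that varies slowly near that fibre.

\begin{lemma}[Weights from almost invariant sets]\label{lem:folner}
Let $R\geq2$ and $x\in X$. Suppose that $E\subset\pi^{-1}(x)$ is finite and non-empty, and that $|E\gamma\symdiff E|\leq\eps|E|$ for all loops $\gamma$ at $x$ of length at most $R$. Then every $\psi\in Q(X)$ with $\|\psi\|=1$ satisfies
\[ h(\psi)\leq C\eps+C\int_{X\setminus B_X(x,R/2-1)}|\psi|. \]
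\end{lemma}
\begin{proof}
Choose $o\in\DD$ over $x$, and regard $E$ as a subset of $\Omega$. Let $F$ be a measurable set of orbit representatives for $\Gamma$ that is contained in the closed Dirichlet domain at $o$. Define a function $u$ on $Y$ by $u(\omega\zeta)=\mathbf 1_E(\omega)/|E|$ for $\zeta\in F$ and $\omega\in\Omega$. Then
\[ u(\omega\zeta)=\mathbf 1_{E\gamma^{-1}}(\omega)/|E|\qquad\text{for $\zeta\in\gamma F$.} \]
Fix a smooth kernel $\beta(z,\zeta)\geq0$ that depends only on $d(z,\zeta)$, vanishes when $d(z,\zeta)\geq1$, and has total mass $1$. Then $w(z)=\int\beta(z,\zeta)u(\zeta)\dA(\zeta)$ is a weight. Since $\int\nabla_z\beta(z,\zeta)\dA(\zeta)=0$, we have
\[ G(z)\leq\int_\DD|\nabla_z\beta(z,\zeta)|\sum_{\omega\in\Omega}\left|u(\omega\zeta)-\frac{\mathbf 1_E(\omega)}{|E|}\right|\dA(\zeta). \]
For $\zeta\in\gamma F$, the sum equals $|E\gamma\symdiff E|/|E|\leq2$. So $G\leq C$ everywhere.

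Now suppose that $d(o,z)\leq R/2-1$ and $\zeta\in B(z,1)\cap\gamma F$. Then $d(\zeta,\gamma o)\leq d(\zeta,o)\leq R/2$, and hence $d(o,\gamma o)\leq R$. Therefore $G\leq C\eps$ on $B_X(x,R/2-1)$, and the claim follows.
\end{proof}

To apply this lemma, we need differentials whose mass lies close to $x$.

\begin{lemma}[Concentrated differentials]\label{lem:concentrated}
Suppose that either
\begin{enumerate}[(i)]
 \item all closed geodesics of $X$ have length at least $\ell>0$, and $x\in X_0$; or\label{item:thick}
 \item $x$ lies on a closed geodesic whose length is less than a suitable absolute constant.\label{item:thin}
\end{enumerate}
Then there is $\psi\in Q(X)$ with $\|\psi\|=1$ and
\begin{equation}\label{eqn:concentrated}
 \int_{X\setminus B_X(x,T)}|\psi|\leq C_1e^{-T}\qquad\text{for all $T\geq0$.}
\end{equation}
The constant $C_1$ depends only on $\ell$ in case \ref{item:thick}, and is absolute in case \ref{item:thin}.
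\end{lemma}
\begin{proof}
In case \ref{item:thick}, normalise $\Gamma$ so that $0$ lies over $x$, and let
\[ \psi_j^\Gamma=\sum_{\gamma\in\Gamma}\gamma^*(z^j\,\mathrm{d}z^2)\qquad(j\geq0). \]
The mass of $\psi_j^\Gamma$ outside $B_X(x,T)$ is at most the Euclidean area of $\DD\setminus B(0,T)$, which is at most $4\pi e^{-T}$. So it is enough to show that $\sup_j\|\psi_j^\Gamma\|\geq c(\ell)$.

If not, then there are surfaces and base points as in \ref{item:thick} whose groups $\Gamma_n$ satisfy $\sup_j\|\psi_j^{\Gamma_n}\|\to0$. By \eqref{eqn:thick}, the $\Gamma_n$-translates of $U=B(0,\ell'/2)$ are pairwise disjoint. After passing to a subsequence, the groups $\Gamma_n$ converge geometrically (that is, in the topology of Chabauty \cite{Cha50}) to a group $\Gamma_\infty$ with the same property. In particular $\Gamma_\infty$ is discrete. It is torsion-free, because being elliptic is an open condition.

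The terms of $\psi_j^{\Gamma_n}$ with $d(0,\gamma0)>T$ have total mass at most $4\pi e^{\ell'/2-T}$ on $U$, for every $n\leq\infty$. If $T$ is not one of the distances $d(0,\gamma0)$ with $\gamma\in\Gamma_\infty$, then the finitely many remaining terms converge to the corresponding terms for $\Gamma_\infty$. Hence $\psi_j^{\Gamma_n}\to\psi_j^{\Gamma_\infty}$ in $L^1(U)$, and so $\psi_j^{\Gamma_\infty}=0$ for all $j$. Polynomials are dense in $Q(\DD)$ and the Poincar\'e series operator is surjective. It follows that $Q(\Gamma_\infty\backslash\DD)=\{0\}$, so $\Gamma_\infty\backslash\DD$ is the thrice-punctured sphere.

Thus $\Gamma_\infty$ contains non-commuting elements $g$ and $g'$ such that $g$, $g'$ and $gg'$ are parabolic. Choose $g_n,g_n'\in\Gamma_n$ converging to $g$ and $g'$. For large $n$, these do not commute, and the translation lengths of $g_n$, $g_n'$ and $g_ng_n'$ are less than $\ell$. So these three elements are parabolic, and $\langle g_n,g_n'\rangle$ uniformises a thrice-punctured sphere. No hyperbolic surface has smaller area, so $\Gamma_n\backslash\DD$ is itself a thrice-punctured sphere. We have excluded this case.

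In case \ref{item:thin}, we may assume that the geodesic is primitive, of length $\lambda\leq1$. The corresponding annular covering of $X$ is the upper half-plane modulo $z\mapsto e^\lambda z$. On it, the differential $\mathrm{d}z^2/z^2$ has density $\cosh^{-2}t$ at distance $t$ from the core. So its total mass is $\pi\lambda$, and its mass at distance at least $T$ from the core is
\[ 2\lambda\int_T^\infty\frac{\mathrm{d}t}{\cosh t}\leq4\lambda e^{-T}. \]
Let $\psi$ be its push-forward to $X$. If $\lambda$ is small, then the $2$-neighbourhood of the core embeds in $X$, and hence $\|\psi\|\geq\pi\lambda-8\lambda e^{-2}\geq\lambda$. The mass of $\psi$ outside $B_X(x,T+1)$ is at most $4\lambda e^{-T}$. So $\psi/\|\psi\|$ is as required.
\end{proof}

\section{Norms and extremal maps: The proof of Theorem~\ref{thm:main}}\label{sec:proofs}

We first prove the two other theorems from the introduction.

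\begin{proof}[Proof of Theorem~\ref{thm:gap}]
The bound \eqref{eqn:gaplower} follows from \eqref{eqn:gapexcess}, Theorem~\ref{thm:cheeger} and Proposition~\ref{prop:expansion}.

For \eqref{eqn:gapupper}, let $\eps>\kappa(R)$, and choose $x\in X_0$ and $E$ satisfying the hypothesis of Lemma~\ref{lem:folner}. For the differential $\psi$ from Lemma~\ref{lem:concentrated}, we obtain
\begin{equation}\label{eqn:combined}
 1-\|\Theta\|\leq\exc(\psi)\leq2h(\psi)\leq C\eps+CC_1e^{-R/2}.
\end{equation}
Now let $\eps\to\kappa(R)$.

If $X$ has arbitrarily short closed geodesics, then $\pi$ is locally amenable by Lemma~\ref{lem:short}. By the same lemma, for any $R$ and any $\eps>0$ we can take $x$ on a very short geodesic. Then \eqref{eqn:combined} holds with an absolute constant $C_1$, and so $\|\Theta\|=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lifts}]
The lift has Beltrami coefficient $\pi^*\mu$, and
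\[ \int_Y(\pi^*\mu)\,\phi=\int_X\mu\,\Theta\phi\qquad\text{for all $\phi\in Q(Y)$.} \]
Suppose that the lift is extremal, and let $(\phi_n)$ be a Hamilton sequence for $\pi^*\mu$. Since $\mu\neq0$, we must have $\|\Theta\phi_n\|\to1$. So the differentials $\psi_n=\Theta\phi_n/\|\Theta\phi_n\|$ form a Hamilton sequence for $\mu$ with $\exc(\psi_n)\to0$. By Theorem~\ref{thm:cheeger}, $h(\psi_n)\to0$.

Conversely, let $(\psi_n)$ be a Hamilton sequence for $\mu$ with $h(\psi_n)\to0$. By Theorem~\ref{thm:cheeger}, there are $\phi_n\in Q(Y)$ with $\Theta\phi_n=\psi_n$ and $\|\phi_n\|\to1$. After normalisation, these form a Hamilton sequence for $\pi^*\mu$. So the lift is extremal by Theorem~\ref{thm:HKRS}.
\end{proof}

To treat all points of Teichm\"uller space, we need to know how $\kappa$ changes under deformation.

\begin{lemma}[Quasiconformal invariance]\label{lem:qc}
For all $K,R\geq1$ there is $R'\geq2$ with the following property. If $f\colon X\to X'$ is $K$-quasiconformal and $\pi'\colon Y'\to X'$ is the covering that corresponds to $\pi$ under $f$, then $\kappa_{\pi'}(R')\geq\kappa_\pi(R)$.
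\end{lemma}
\begin{proof}
Lift $f$ to $\DD$. By the Schwarz lemma for quasiconformal maps, there is a homeomorphism $\chi$ of $[0,\infty)$, depending only on $K$, such that $d(f(z),f(\zeta))\leq\chi(d(z,\zeta))$.

Suppose that $f(z)$ lies over $X_0'$. Then every parabolic element of $\Gamma$ moves $z$ by at least $\chi^{-1}(2\arsinh(1/2))$. Hence $z$ is within a distance $L=L(K)$ of a point $\zeta$ over $X_0$. If $\gamma\in\Gamma$ moves $\zeta$ by at most $R$, then $f\gamma f^{-1}$ moves $f(z)$ by at most $\chi(R+2L)$. Conjugation by $f$ identifies the two actions on cosets, so we may take $R'=\max\{2,\chi(R+2L)\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\kappa$ is non-decreasing, the equivalence of \ref{item:norm} and \ref{item:local} follows from Theorem~\ref{thm:gap}.

Assume \ref{item:local}. For each $n\geq2$, choose $x_n\in X_0$ at which the hypothesis of Lemma~\ref{lem:folner} holds with $R=n$ and $\eps=1/n$. If $X$ has arbitrarily short closed geodesics, we choose $x_n$ on a very short one, using Lemma~\ref{lem:short}. In either case, Lemma~\ref{lem:concentrated} provides differentials $\psi_n$ of norm $1$ that satisfy \eqref{eqn:concentrated} at $x_n$, with $C_1$ independent of $n$. By Lemma~\ref{lem:folner}, $h(\psi_n)\to0$.

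Suppose first that $(x_n)$ has a bounded subsequence. Along it, the balls $B_X(x_n,n/2-1)$ eventually contain any given compact set. So Lemma~\ref{lem:folner} shows that $h(\psi)=0$ for every $\psi\neq0$. Fix such a differential and set $\mu=\bar\psi/(2|\psi|)$.

Otherwise, we can pass to a subsequence and relabel so that the balls $B_X(x_n,n)$ are pairwise disjoint. Set $\mu=\bar\psi_n/(2|\psi_n|)$ on the $n$th ball, and $\mu=0$ elsewhere. By \eqref{eqn:concentrated},
\[ \left|\int_X\mu\psi_n\right|\geq\frac12-C_1e^{-n}. \]
In both cases $\|\mu\|_\infty=1/2$, and $\mu$ has a Hamilton sequence along which $h$ tends to zero. By Theorems~\ref{thm:HKRS} and~\ref{thm:lifts}, a map with Beltrami coefficient $\mu$ is extremal and has an extremal lift. So \ref{item:local} implies \ref{item:lift}. Clearly \ref{item:lift} implies \ref{item:pair}.

Finally, suppose that \ref{item:local} fails, so that $\kappa(R)>0$ for some $R$. Let $D>0$. By Lemma~\ref{lem:qc} and \eqref{eqn:gaplower}, there is $\lambda<1$ such that $\|\Theta_{\pi'}\|\leq\lambda$ at every point of $\Teich(X)$ within distance $3D+1$ of the base point. For any hyperbolic surface, the Teichm\"uller distance is the path metric of the Finsler norm dual to the $L^1$-norm on quadratic differentials \cite{OB71}. Since the derivative of $\pi^*$ is the adjoint of $\Theta_{\pi'}$, it has norm at most $\lambda$ on this ball. An almost shortest path between two points within distance $D$ of the base point stays in this ball. Hence $\pi^*$ is $\lambda$-Lipschitz on the ball of radius $D$. This proves the last claim of the theorem, and shows that \ref{item:pair} fails.
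\end{proof}

\section{Examples}\label{sec:ex}

We end by testing the criterion on three classes of coverings. The first is that of the classical Poincar\'e series, for which Theorem~\ref{thm:main} reduces to a condition of bounded geometry; compare \cite{Oht92,BD96} for earlier work on this case.

\begin{cor}[Universal coverings]\label{cor:universal}
The operator $\Theta\colon Q(\DD)\to Q(X)$ has norm less than $1$ if and only if the injectivity radius of $X$ is bounded above and the lengths of the closed geodesics of $X$ are bounded away from zero. In this case, $1-\|\Theta\|$ has a positive lower bound that depends only on these two bounds.
\end{cor}
\begin{proof}
If the injectivity radius is unbounded, then for every $R$ there is a point of $X_0$ at which all loops of length at most $R$ are trivial. So the covering is locally amenable. Short geodesics are covered by Theorem~\ref{thm:gap}.

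Now suppose that the injectivity radius is at most $I$ and that all closed geodesics have length at least $\ell$. Let $z$ lie over $X_0$, and choose $\gamma_1\neq1$ with $d(z,\gamma_1z)\leq2I$. Let $g$ generate the centraliser of $\gamma_1$. Move $z$ a distance $T$ directly away from the axis of $g$, or from its fixed point if $g$ is parabolic, and call the resulting point $z'$. By \eqref{eqn:thick},
\[ \sinh\bigl(d(z',gz')/2\bigr)\geq\cosh T\cdot\sinh(\ell'/2). \]
For a suitable $T=T(I,\ell)$, every non-trivial power of $g$ therefore moves $z'$ by more than $2I$. Some $\gamma_2\neq1$ moves $z'$ by at most $2I$, and this element does not commute with $\gamma_1$. Both $\gamma_1$ and $\gamma_2$ move $z$ by at most $R=2I+2T+2$.

Two non-commuting elements of a torsion-free Fuchsian group form a basis of a free subgroup. This subgroup acts freely on $\Omega=\Gamma$, so the associated graph is a forest. Hence $|E\cap E\gamma_1|+|E\cap E\gamma_2|<|E|$ for every finite non-empty $E\subset\Omega$, and thus $|E\gamma_i\symdiff E|>|E|$ for $i=1$ or $i=2$. So $\kappa(R)\geq1$, and \eqref{eqn:gaplower} applies.
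\end{proof}

For other coverings, bounded geometry and non-amenability together do not suffice, even when the deck group is free.

\begin{prop}[A non-amenable covering of norm one]
There are a surface $X$, with injectivity radius bounded above and away from zero, and a regular covering $Y\to X$, with deck group free of rank $2$, such that $\|\Theta\|=1$.
\end{prop}
\begin{proof}
Let $X$ be an infinite cyclic covering of a closed hyperbolic surface. Since $X$ has infinite genus, it contains two disjoint simple closed curves whose union does not separate it. Recording the signed crossings of a loop with these curves, in order, defines a homomorphism from the fundamental group of $X$ onto the free group of rank $2$. Let $Y$ correspond to its kernel. At a point whose distance from both curves exceeds $R$, every loop of length at most $R$ acts trivially on the fibre. So the covering is locally amenable.
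\end{proof}

On the other hand, the criterion of Theorem~\ref{thmout:mcm} remains valid for surfaces of infinite type when the covering is periodic.

\begin{cor}[Periodic coverings]
Suppose that $\Gamma$ and $H$ are both normalised by a cocompact Fuchsian group. Then $\|\Theta\|=1$ if and only if the covering is amenable.
\end{cor}
\begin{proof}
Amenable coverings are always locally amenable. Conversely, suppose that the covering is locally amenable, and let $S\subset\Gamma$ be finite. Conjugation by the cocompact group preserves $\Gamma$ and its action on $\Omega=H\backslash\Gamma$. We may therefore take all base points in Definition~\ref{def:local} to lie in a fixed compact subset of $\DD$. For large $R$, the elements of $S$ move every point of this set by at most $R$. So $\kappa(R)=0$ provides finite sets that are almost invariant under $S$, and the covering is amenable. The claim now follows from Theorem~\ref{thm:main}.
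\end{proof}

\end{document}
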